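\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cla}[thm]{Claim}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\bm}{{\mathbf m}}
\newcommand{\cl}{\big\langle\!\big\langle}
\newcommand{\cri}{\big\rangle\!\big\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}

\title{On the lowest weight of a modular form vanishing on the Jacobians of Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

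\begin{document}
\maketitle

\begin{abstract}
The Schottky problem asks for the equations of the Jacobians among the principally polarized abelian varieties of dimension $g$. For $g=4$ there is a single equation, a Siegel modular form of weight $8$. We show that for large $g$ the lowest weight of a non-zero Siegel modular form vanishing on all Jacobians is $g^{1/2+o(1)}$. More precisely, it lies between $c\sqrt g/(\log g)^{3/2}$ and $6\sqrt g$. The main step is to prove that the theta series of the even unimodular lattices of rank $n$ stay linearly independent on the Jacobian locus as soon as $g\geq Cn^2(\log n)^3$. The exponent $2$ cannot be lowered.
\end{abstract}

\section{Introduction}

The \textit{principally polarized abelian varieties} (PPAVs) of dimension $g$ are parametrized by the quotient $\mathcal A_g$ of the Siegel upper half space $\HH_g$ by $Sp(2g,\Z)$. A compact Riemann surface of genus $g$ with a canonical homology basis has a \textit{period matrix} $\tau\in\HH_g$, which represents its \textit{Jacobian}. We write $\J_g\subset\HH_g$ for the set of all period matrices. For $g\geq4$ it has positive codimension, and the Schottky problem asks for a description of it.

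The homogeneous coordinates of $\mathcal A_g$ are the \textit{Siegel modular forms}. A form of \textit{weight} $k$ is a holomorphic function $F$ on $\HH_g$ with
\[
F\big((A\tau+B)(C\tau+D)^{-1}\big)=\det(C\tau+D)^kF(\tau)\quad\text{for all }\begin{pmatrix}A&B\\C&D\end{pmatrix}\in Sp(2g,\Z).
\]
We call a non-zero form that vanishes on $\J_g$ a \textit{Schottky relation}, and we put
\[
w_g=\min\{k\mid\text{there is a Schottky relation of weight $k$ in genus $g$}\}.
\]
So $w_g$ is the degree of the simplest equation satisfied by all Jacobians. By the work of Schottky and Igusa \cite{ig}, $w_4=8$. Explicit relations in higher genus, of very large degree, come from the Schottky--Jung identities \cite{vg,fgs}.

The study of $\J_g$ for large $g$ was begun by Buser and Sarnak \cite{bs}. They proved that the lattice of a Jacobian has a non-zero vector of squared norm $O(\log g)$, while the minimum can have order $g$ for a general PPAV. Muetzel \cite{mu} obtained the same bound for the second successive minimum, and Balacheff, Parlier and Sabourau \cite{bps} for almost $g$ minima. These results give inequalities. Recently Bakker and Grushevsky \cite{bg} used the collars of \cite{bs} to obtain equations: cusp forms of small enough slope are Schottky relations. This gives no bound on the weight, and a non-zero cusp form has weight at least $g/2$ in any case.

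The forms of weight below $g/2$ are known. Let $\LL_n$ be the finite set of isometry classes of positive definite even unimodular lattices of rank $n$, where $8\mid n$. For a tuple $v=(v_1,\dots,v_g)$ of vectors let $T(v)=(\langle v_i,v_j\rangle)$ be its Gram matrix. The \textit{theta series} of $L\in\LL_n$,
\[
\theta_L(\tau)=\sum_{v\in L^g}q^{T(v)},\qquad q^T=\exp\big(\pi\sqrt{-1}\,\tr(T\tau)\big),
\]
has weight $n/2$. By a theorem of Freitag \cite{fr}, every form of weight $k$ with $0<2k<g$ is a linear combination of the $\theta_L$ with $L\in\LL_{2k}$. In particular it is zero unless $4\mid k$. Schottky's relation is the difference of the two theta series of rank $16$. This difference vanishes on the hyperelliptic Jacobians of every genus \cite{po}, but not on $\J_5$ \cite{gs}. The result closest to ours is due to Codogni and Shepherd-Barron \cite{csb}:

\begin{thm}
No non-trivial linear combination of the $\theta_L$, $L\in\LL_n$, vanishes on $\J_g$ for every $g$. Equivalently, $w_g\to\infty$.
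\label{thm:csb}
\end{thm}

We know of no earlier result on the rate of growth. We determine it up to a logarithmic factor:

\begin{thm}
There is a constant $c>0$ such that for all sufficiently large $g$
\[
c\,\frac{\sqrt g}{(\log g)^{3/2}}\;\leq\;w_g\;\leq\;6\sqrt g .
\]
\label{thm:main}
\end{thm}

The lower bound is the harder half. It follows from the next theorem, whose proof does not use \textbf{Theorem~\ref{thm:csb}}.

\begin{thm}
There is a constant $C$ such that for $g\geq Cn^2(\log n)^3$ the restrictions to $\J_g$ of the theta series $\theta_L$, $L\in\LL_n$, are linearly independent.
\label{thm:indep}
\end{thm}

Applied to two lattices it gives:

\begin{cor}
If $g\geq Cn^2(\log n)^3$, then an even unimodular lattice of rank $n$ is determined up to isometry by the values of its theta series on the Jacobians of genus $g$.
\end{cor}

The upper bound follows from a dimension count.

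\begin{thm}
For all sufficiently large $g$ and all $k\leq g$, the restrictions to $\J_g$ of the Siegel modular forms of weight $k$ span a space of dimension at most $g^{16g}$.
\label{thm:dim}
\end{thm}

In a weight close to $6\sqrt g$ and divisible by $4$, the space of all forms has dimension more than $g^{17g}$. So the change is abrupt. Slightly below weight $\sqrt g$ no form vanishes on the Jacobians, and slightly above it the Schottky relations fill a subspace of negligible relative codimension. We do not close the logarithmic gap in \textbf{Theorem~\ref{thm:main}}. Our relations are not explicit, and we do not claim that they cut out $\J_g$.

The proof of \textbf{Theorem~\ref{thm:indep}} uses surfaces with many short non-separating geodesics. The idea that one more thin handle differentiates a modular form once is from \cite{csb}. The use of such handles to detect the Lie algebra of a vertex algebra is due to Gaberdiel and Volpato \cite{gv}; see also \cite{cc}. Two further points are needed here. First, the roots of a lattice contribute terms of the same order as the derivative, and these have to be removed with few handles. We do this by invariant theory. Second, one derivative per handle is not enough for the exponent $2$. We obtain many derivatives from each handle, and we control the resulting error terms by identifying the lattice layer by layer, from its short vectors to its long ones.

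\section{Relating theta series on the Jacobian locus to the handles of the surface}

From now on $C$ denotes absolute constants, which may change from line to line.

Choose distinct points $z_1,w_1,\dots,z_g,w_g\in\C$ and small non-zero numbers $\rho_1,\dots,\rho_g$. Remove small disks around the points from the Riemann sphere and join their boundaries in pairs by $(z-z_i)(z'-w_i)=\rho_i$. We call the result a \textit{sewn surface} with $g$ \textit{handles}. The expansion of its period matrix is classical (\cite{fa}, chap.~III, and \cite{ya}). For every integral symmetric matrix $T$ with even diagonal,
\begin{equation}
q^T=\prod_i\rho_i^{T_{ii}/2}\cdot U^T,\qquad U^T=\prod_iU_{ii}^{T_{ii}/2}\prod_{i<j}U_{ij}^{T_{ij}},
\label{eq:U}
\end{equation}
where the $U_{ij}$ are holomorphic functions of $\rho$ without zeros near $\rho=0$. At $\rho=0$ we have
\[
U_{ii}=-\frac1{(z_i-w_i)^2},\qquad U_{ij}=\frac{(z_i-z_j)(w_i-w_j)}{(z_i-w_j)(w_i-z_j)},
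\]
and, for $l\neq i,j$,
\begin{equation}
\frac{\partial\log U_{ij}}{\partial\rho_l}=-\omega_i(z_l)\omega_j(w_l)-\omega_j(z_l)\omega_i(w_l),\qquad\omega_i(z)=\frac1{z-z_i}-\frac1{z-w_i}.
\label{eq:first}
\end{equation}
Thus $\theta_L$ becomes a convergent power series in $\rho$. The coefficient of $\rho^\bm=\prod\rho_i^{m_i}$ involves only the finitely many $v$ with $|v_i|^2\leq2m_i$ for all $i$. We call $m_i$ the \textit{level} of the $i$-th handle.

For $g\geq2$ the sewn surfaces contain an open subset of Teichm\"uller space, and $\J_g$ is the holomorphic image of this connected manifold. So a holomorphic function on $\HH_g$ that vanishes for all sewn surfaces vanishes on $\J_g$. Pinching separating curves shows that it also vanishes at every block diagonal matrix whose blocks are period matrices.

To treat the handles of level $1$ we use the lattice vertex algebra $V$ of $L\in\LL_n$. We need the following standard facts (see \cite{ka}, chap.~5).

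\begin{itemize}
\item $V$ is graded by weight, $V=\bigoplus_{m\geq0}V_m$ with $V_0=\C$, and by charge, $V=\bigoplus_{v\in L}V^v$. For $b_1,\dots,b_p\in V$ the correlation function $\cl b_1(y_1)\cdots b_p(y_p)\cri_L$ is rational in the $y_i$ and multilinear in the $b_i$. So we may insert a tensor $t\in V^{\otimes p}$, written $t(y_1,\dots,y_p)$.
\item $\fg_L=V_1$ is a reductive Lie algebra with Cartan subalgebra $\fh=L\otimes\C$. Its roots are the vectors of squared norm $2$ in $L$, so its simple factors have type $A$, $D$ or $E$. The inner product extends to an invariant form on $\fg_L$. For $a,b\in\fg_L$ we have inside correlation functions
\begin{equation}
a(y)b(y')=\frac{\langle a,b\rangle}{(y-y')^2}+\frac{[a,b](y')}{y-y'}+O(1).
\label{eq:ope}
\end{equation}
For $a\in\fh$ and $b\in V^v$, the residue of $a(y)b(y')$ at $y=y'$ is $\langle a,v\rangle\,b(y')$.
\item The simply connected compact group $K$ belonging to $[\fg_L,\fg_L]$ acts on $V$. It preserves the weights, the correlation functions and the invariant bilinear form of $V$, and it acts on $\fg_L$ by the adjoint action.
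\end{itemize}

Let $\gamma_m\in V_m\otimes V_m$ be the tensor dual to the bilinear form of $V$. It is $K$-invariant, and $\gamma_m=\sum_v\gamma_{m,v}$ with $\gamma_{m,v}\in V^v\otimes V^{-v}$. We have $\gamma_1=-\Omega$, where $\Omega\in\fg_L\otimes\fg_L$ is dual to $\langle\cdot,\cdot\rangle$. The link with period matrices is the sewing formula for free bosons \cite{tu,tw}. For every $v\in L^g$, as formal power series,
\begin{equation}
\sum_{\bm}\rho^\bm\,\cl\prod_{i=1}^g\gamma_{m_i,v_i}(z_i,w_i)\cri_L=Z\cdot q^{T(v)}.
\label{eq:sew}
\end{equation}
Here $Z=1+O(\rho)$ is the partition function of the Heisenberg algebra of rank $n$, which does not depend on $L$ or $v$.

\begin{defi}
A \textbf{diagram} is a finite graph whose vertices are trivalent and cyclically oriented, and whose edges may have free ends, called legs. Its \textbf{size} is its number of edges. Its value on a Lie algebra $\fg$ with a non-degenerate invariant form is the tensor, with one factor for each leg, obtained by placing $\Omega$ on each edge and contracting with $\langle[a,b],c\rangle$ at each vertex. A circle without vertices counts as one edge and has value $\dim\fg$. A \textbf{formula of size at most $E$} is a linear combination of diagrams of size at most $E$ with the same ordered set of legs.
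\end{defi}

We identify $\fg$ with its dual. Size is subadditive under tensor products and contractions. The value of a connected diagram with at least one vertex on a reductive algebra is the sum of its values on the simple factors.

\begin{lem}
Suppose that $\sum_Lc_L\theta_L$ vanishes on $\J_G$. Let $g\leq G$, and let $\Delta$ be a formula of size at most $G-g$ with $p$ legs. Then for all $m_1,\dots,m_g$
\[
\sum_Lc_L\,\cl\Delta(\fg_L)(y_1,\dots,y_p)\prod_{i=1}^g\gamma_{m_i}(z_i,w_i)\cri_L=0.
\]
\label{lem:insert}
\end{lem}

\textbf{proof of Lemma~\ref{lem:insert}} We may assume that $\Delta$ is a diagram with $E$ edges. Sum \eqref{eq:sew} in genus $G$ over $v$ and over $L$, with coefficients $c_L$. The result is zero. Take the coefficient in which the first $g$ handles have levels $m_i$, the next $E$ have level $1$, and the others have level $0$. This is the asserted identity with $\Omega^{\otimes E}$ in place of $\Delta$. By \eqref{eq:ope}, passing to a Laurent coefficient as two insertion points meet applies the bracket or the form to the two factors. These operations produce $\Delta$ from $\Omega^{\otimes E}$. $\square$

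\section{General bounds for invariant tensors, generators and interpolating polynomials}

Let $\Omega_\fh\in\fh\otimes\fh$ be dual to the inner product. Inserting $\Omega_\fh$ differentiates a theta series. If $L$ has roots, then $\Omega_\fh$ is not $K$-invariant and is not the value of any formula. We will use instead
\[
t_N(L)=\int_K(x\cdot\Omega_\fh)^{\otimes N}\,dx\ \in\ \fg_L^{\otimes2N},
\]
where $dx$ is the Haar probability measure. We first show that this is the value of a formula whose size grows only linearly in $N$. Simple Lie algebras always carry the form for which roots have squared norm $2$.

\begin{lem}
Let $\fs$ be a simple Lie algebra of type $A$, $D$ or $E$ and of rank at most $n$.
\begin{itemize}
\item[a)] Every $\Aut(\fs)$-invariant tensor in $\fs^{\otimes p}$, $p\geq1$, is the value on $\fs$ of a combination of connected diagrams of size at most $Cp$.
\item[b)] There is a combination $\Pi_\fs$ of connected diagrams of size at most $Cn$, with two legs and at least one vertex, which acts as the identity on $\fs$ and as zero on every other simple algebra of type $A$, $D$ or $E$ and of rank at most $n$.
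\end{itemize}
\label{lem:simple}
\end{lem}

\textbf{proof of Lemma~\ref{lem:simple}} Let $h$ be the Coxeter number of $\fs$, and let $\Omega_{ij}$ be the action of $\Omega$ on the factors $i,j$ of $\fs^{\otimes p}$. The Casimir operator on $\fs^{\otimes p}$ is $2hp+2\sum_{i<j}\Omega_{ij}$, and its kernel consists of the $\fs$-invariants. For $p=2,3$ it has a bounded number of eigenvalues. Indeed, for the classical algebras only constituents of products of at most six copies of the standard representation and its dual occur. Hence the projections $\pi_2$ and $\pi_3$ onto the invariants are values of formulas of bounded size.

On the invariants of $\fs\otimes\fs$ we have $\Omega_{12}=-2h\neq0$. So $\pi_2$ is a polynomial in $\Omega_{12}$ without constant term, and hence a combination of connected diagrams. As a tensor, $\pi_2=\Omega\otimes\Omega/\dim\fs$. We can therefore join two components of a diagram by a bounded increase in size. Components without legs are constants and may be dropped. So it is enough to prove a) without connectedness. There are three cases.\\

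\textbf{Case 1.} \textit{$\fs=\mathfrak{sl}_r$ with $r\geq3$}\\
The invariants are spanned by products of traces of words \cite{we}. Write
\[
xy=\tfrac12[x,y]+x*y+\tfrac1r\tr(xy)\cdot1,
\]
and put $d(x,y,z)=\tr((x*y)z)$, a non-zero symmetric form. Then every invariant is a combination of diagrams with at most $p$ vertices, each of which carries either $f=\langle[\cdot,\cdot],\cdot\rangle$ or $d$. The automorphism $x\mapsto-x^t$ fixes $f$ and changes the sign of $d$. Averaging over it leaves only the diagrams with an even number of $d$-vertices. The $\fs$-invariants of $\fs^{\otimes3}$ are spanned by the orthogonal tensors $f$ and $d$, so $\pi_3=\alpha\,f\otimes f+\beta\,d\otimes d$ with $\beta\neq0$. Each pair of $d$-vertices can thus be replaced by a formula of bounded size.\\

\textbf{Case 2.} \textit{$\fs=\mathfrak{so}_r$ with $r\geq10$ even}\\
The $O(r)$-invariants are again spanned by products of traces of words \cite{we}. By the Poincar\'e--Birkhoff--Witt theorem, a word is a combination of symmetrized products of iterated brackets in which each letter occurs once. It therefore suffices to express $\tr y^j$ by a formula of size $O(j)$ and to polarize. For odd $j$ this trace is zero. The identity
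\[
\tr(\ad y)^4=(r-8)\tr y^4+3(\tr y^2)^2
\]
shows, after polarization, that the symmetrized product of three matrices is given by a formula of bounded size. Iterating this product gives the odd powers of $y$, and $\tr y^j=2\langle y,y^{j-1}\rangle$ for even $j$.\\

\textbf{Case 3.} \textit{$\fs$ has type $A_1$, $D_4$, $E_6$, $E_7$ or $E_8$}\\
We use Tannaka duality in the form given in \cite{sc}. A graded subalgebra of the tensor algebra of a Euclidean space which contains the inner product and is closed under permutations and contractions is the full algebra of invariants of its pointwise stabilizer. Applied to the compact form of $\fs$, this shows that every $\Aut(\fs)$-invariant tensor is the value of some formula. By Hilbert's finiteness theorem and Weyl's polarization theorem \cite{we}, every such tensor is a combination of products of invariant tensors of bounded degree. These lie in a fixed finite-dimensional space, so they are values of formulas of bounded size. Only five algebras are involved, so the bound is absolute. This proves a).\\

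For b), the Casimir operator on $\fs$ is a connected diagram with two legs and acts as $2h$. It distinguishes algebras with different Coxeter numbers. If $\fs'\not\cong\fs$ has the same Coxeter number, then $\dim\fs'\neq\dim\fs$ by the classification. One polynomial in $\Omega_{12}$ of bounded degree and without constant term gives $\pi_2$ for both algebras. Its partial trace acts as $1/\dim\fs$ on $\fs$ and as $1/\dim\fs'$ on $\fs'$. So for each of the at most $2n+3$ other types $\fs'$ there is a combination of connected diagrams of bounded size that acts as $1$ on $\fs$ and as $0$ on $\fs'$. Let $\Pi_\fs$ be the composition of all of these with $1/(2h)$ times the Casimir operator. $\square$

\begin{lem}
Every non-empty set $\LL\subset\LL_n$ has a non-empty subset $\LL'$ with the following property. For every $N$ there is a formula of size at most $C(N+n^2)$ whose value on $\fg_L$ is $t_N(L)$ for $L\in\LL'$ and is zero for $L\in\LL\setminus\LL'$.
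\label{lem:cartan}
\end{lem}

\textbf{proof of Lemma~\ref{lem:cartan}} Among the $\fg_L$ with $L\in\LL$ choose one, $\fg$, with the largest number $p\leq n$ of simple factors. Let $\LL'$ consist of the $L\in\LL$ with $\fg_L\cong\fg$. The number $p_\fs(\fg_L)$ of factors of type $\fs$ equals $\tr\Pi_\fs/\dim\fs$. Hence
\[
\prod_\fs\binom{p_\fs(\fg_L)}{p_\fs(\fg)}
\]
is the value of a formula without legs of size at most $Cn^2$. By the choice of $\fg$ it is $1$ on $\LL'$ and $0$ on $\LL\setminus\LL'$. We multiply by this formula, and it remains to express $t_N$ for $\fg$.

Let $\fs_1,\dots,\fs_p$ be the simple factors of $\fg$. We have $\Omega_\fh=\Omega+\sum_aB_a$, where $B_a\in\fs_a\otimes\fs_a$ is the dual tensor of the form on $\fh\cap\fs_a$ minus that of the form on $\fs_a$. Expand $t_N$ accordingly. The group $K$ is a product over the factors, so each term is a product of copies of $\Omega$ and of tensors
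\[
\int_K(x\cdot B_a)^{\otimes j}\,dx
\]
with \textit{distinct} indices $a$. Such a tensor is invariant under all of $\Aut(\fs_a)$, since the diagram automorphisms fix $B_a$. It depends only on $j$ and the type of $\fs_a$.

Inclusion--exclusion over coincidences of the indices removes the condition that they be distinct. This writes $t_N$ as a combination of products of copies of $\Omega$ and of at most $p$ tensors of the form
\[
\sum_{a:\ \fs_a\cong\fs}t(\fs_a),
\]
where $t$ is an $\Aut(\fs)$-invariant tensor. If $t$ has degree $j$, express it by connected diagrams as in \textbf{Lemma~\ref{lem:simple}} and attach $\Pi_\fs$ to one leg. The value on $\fg$ is the sum above, and the size is at most $C(j+n)$. The total size is at most $C(N+pn)$. $\square$\\

We can now differentiate a relation $N$ times with $O(N+n^2)$ handles.

\begin{lem}
Suppose that a non-trivial combination $\sum_{L\in\LL_n}c_L\theta_L$ vanishes on $\J_G$. Then there is a non-empty set $\LL'$ of lattices with $c_L\neq0$ such that
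\[
\sum_{L\in\LL'}c_L\sum_{v\in L^g}P(T(v))\,q^{T(v)}=0\quad\text{on the closure of }\J_g\text{ in }\HH_g
\]
whenever $g\geq2$, $P$ is a polynomial of degree at most $N$ in the matrix entries, and $g+C(N+n^2)\leq G$.
\label{lem:diff}
\end{lem}

\textbf{proof of Lemma~\ref{lem:diff}} Apply \textbf{Lemma~\ref{lem:cartan}} to $\LL=\{L\mid c_L\neq0\}$. We may assume that $P$ is a monomial of degree $N$. By \textbf{Lemma~\ref{lem:insert}},
\[
\sum_{L\in\LL'}c_L\,\cl t_N(L)(y_1,\dots,y_{2N})\prod_{i=1}^g\gamma_{m_i}(z_i,w_i)\cri_L=0.
\]
The correlation functions and the $\gamma_m$ are $K$-invariant, so we may replace $t_N(L)$ by $\Omega_\fh^{\otimes N}$. Taking residues of the two factors of one $\Omega_\fh$ at $z_i$ and $z_j$ multiplies the term of charges $v$ by $\langle v_i,v_j\rangle$. We do this for each factor of $P$, sum over the levels by \eqref{eq:sew}, and divide by $Z$. This gives the identity for all sewn surfaces, and hence on the closure of $\J_g$. $\square$\\

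The next lemma is known. It combines the counting argument of \cite{rs} with the method of \cite{ba}, and we include the short proof.

\begin{lem}
Every $L\in\LL_n$ is generated by its vectors $v$ with $|v|^2\leq4n\log(n+1)$.
\label{lem:gen}
\end{lem}

\textbf{proof of Lemma~\ref{lem:gen}} For $v\in L$ with $|v|^2=2j$, the polynomial $\prod_{c=-2j}^{2j-1}(\langle v,y\rangle-c)$ in $y$ vanishes at all lattice vectors of this norm except $v$. These polynomials are therefore independent, and there are at most $(n+1)^{4j}$ such vectors. With $t^2=\log(n+1)$ we get $\sum_{v\neq0}e^{-\pi t^2|v|^2}\leq\frac12$. As $L$ is self-dual, Poisson summation gives for every $y\in L\otimes\R$
\[
\sum_ve^{-\pi|v-y|^2/t^2}\geq\tfrac12t^n,\qquad\sum_ve^{-\pi|v-y|^2/(4t^2)}\leq\tfrac32(2t)^n.
\]
If $|v-y|^2>nt^2$ for all $v$, the first sum is at most $e^{-3\pi n/4}$ times the second, which is impossible. So the covering radius is at most $t\sqrt n$. The lattice is generated by the vectors joining the centers of adjacent Voronoi cells, and these have length at most $2t\sqrt n$. $\square$\\

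Finally we need an interpolation lemma. Its proof is a form of Siegel's multiplicity argument on a real torus. It saves a factor $\sqrt p$ over interpolation in each coordinate separately.

\begin{lem}
Let $b_1,\dots,b_p$ be a basis of a Euclidean space, with $|b_i|\leq\beta$. Let $Y$ be the set of vectors $y$ with $|y|\leq R$ and $\langle y,b_i\rangle\in\Z$ for all $i$. Then there is a polynomial of degree at most $9R\beta\sqrt p$ that equals $1$ at $0$ and vanishes on $Y\setminus\{0\}$.
\label{lem:inter}
\end{lem}

\textbf{proof of Lemma~\ref{lem:inter}} Put $D=\lfloor9R\beta\sqrt p\rfloor$. If the lemma fails, there are numbers $c_y$, $y\in Y$, not all zero, with $\sum c_yP(y)=0$ for all $P$ of degree at most $D$. The function
\[
f(x)=\sum_{y\in Y}c_y\exp\big(2\pi\sqrt{-1}\,\langle y,x\rangle\big)
\]
is non-zero, is periodic under $\sum\Z b_i$, and has vanishing derivatives up to order $D$ at $0$. Normalize it by $\max|f|=1$. The period lattice has covering radius at most $\frac12\beta\sqrt p$, so $|f(x_0)|=1$ for some $x_0$ with $|x_0|\leq\frac12\beta\sqrt p$. The function $t\mapsto f(tx_0)$ is bounded by $1$ on $\R$ and has exponential type at most $\sigma=\pi R\beta\sqrt p$. Bernstein's inequality and Taylor's formula give
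\[
1\leq\frac{\sigma^{D+1}}{(D+1)!}\leq\Big(\frac{e\sigma}{D+1}\Big)^{D+1}.
\]
This is impossible, because $e\pi<9$. $\square$

\section{Main theorems}

\textbf{proof of Theorem~\ref{thm:indep}} Suppose that a non-trivial combination $\sum c_L\theta_L$ vanishes on $\J_G$, and let $\LL'$ be given by \textbf{Lemma~\ref{lem:diff}}. We will choose $\Lambda\in\LL'$ and show that $c_\Lambda=0$ if $G\geq Cn^2(\log n)^3$. This is the required contradiction.\\

\textbf{Step 1.} \textit{The lattice $\Lambda$ and its generators}\\

Let $S$ be the least integer with $2^S\geq2n\log(n+1)$. For $0\leq s\leq S$ let $L_s\subset L$ be the sublattice generated by the vectors with $|v|^2\leq2^{s+1}$. By \textbf{Lemma~\ref{lem:gen}}, $L_S=L$. Choose $\Lambda\in\LL'$ such that the sequence
\[
(\rk\Lambda_0,\,-\det\Lambda_0,\,\rk\Lambda_1,\,-\det\Lambda_1,\dots)
\]
is lexicographically largest. Here $\det$ is the Gram determinant, and it is $1$ for the zero lattice.

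For $s=0,1,\dots,S$ in turn, keep adding a vector of squared norm at most $2^{s+1}$ that is not in the group generated so far, until $\Lambda_s$ is generated. This gives vectors $a_1,\dots,a_r$. Write $s(j)$ for the stage at which $a_j$ is added, and $|a_j|^2=2h_j$. Let $I_s$ be the set of indices of stage $s$ at which the rank increases.

The rank increases $n$ times, and each time the determinant is multiplied by at most $2^{S+1}$. Every other step divides the determinant by at least $4$, and the final determinant is $1$. Hence
\[
r\leq n+\tfrac12n(S+1)\leq Cn\log n.
\]

A \textit{configuration} is a pair $(L,v)$ with $L\in\LL'$, $v\in L^r$ and $|v_j|^2=2h_j$ for all $j$. We call it \textit{correct at stage $s$} if
\[
\langle v_i,v_j\rangle=\langle a_i,a_j\rangle\quad\text{for all }i\in I_s\text{ and all }j>i.
\]

\begin{cla}
If $(L,v)$ is correct at the stages $0,\dots,s$, then there is an isometry $\phi$ of $\Lambda_s$ onto $L_s$ with $\langle\phi(u),v_j\rangle=\langle u,a_j\rangle$ for all $u\in\Lambda_s$ and all $j$.
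\label{cla:layer}
\end{cla}

\textbf{proof of Claim~\ref{cla:layer}} Let $J=I_0\cup\dots\cup I_s$. The $a_i$ with $i\in J$ form a basis of $\Lambda_s\otimes\R$, and $a_i\mapsto v_i$ defines a linear isometry $\phi$ into $L\otimes\R$. Let $j\notin J$ and $s(j)\leq s$. Then $a_j$ lies in the span of the $a_i$ with $i\in J$, $i<j$. The orthogonal projection of $v_j$ onto the span of the corresponding $v_i$ is $\phi(a_j)$, and it has the same norm as $v_j$. So $v_j=\phi(a_j)$ for all $j$ with $s(j)\leq s$. This gives the identity for these $j$. For the other $j$ it holds by correctness.

It follows that $\phi(\Lambda_t)\subset L_t$ for all $t\leq s$. If one of these inclusions were strict, then at the first such $t$ the lattice $L_t$ would have larger rank than $\Lambda_t$, or the same rank and smaller determinant. This contradicts the choice of $\Lambda$. $\square$\\

\textbf{Step 2.} \textit{Polynomials that test correctness}\\

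For each $s$ there is a polynomial $P_s$ in the entries of a symmetric $r\times r$ matrix, of degree at most
\[
D_s=36\,r\sqrt{n\,2^{S+s}},
\]
such that $P_s(T(v))$ is $1$ on the configurations that are correct at stage $s$ and $0$ on all others.

To construct it, fix $j$ and put $J=\{i\in I_s\mid i<j\}$. We may assume that $J$ is not empty. Apply \textbf{Lemma~\ref{lem:inter}} to the vectors $a_i$, $i\in J$, with $\beta=2^{(s+1)/2}$ and $R=2\cdot2^{(S+1)/2}$. Regard the resulting polynomial as a function of the coordinates $\langle y,a_i\rangle$, and substitute $T_{ij}-\langle a_i,a_j\rangle$ for them. Let $P_s$ be the product of these polynomials over $j$.

Clearly $P_s=1$ on configurations that are correct at stage $s$. For any other configuration take the least $j$ at which correctness fails. Then $(v_i)_{i\in J}$ and $(a_i)_{i\in J}$ have the same Gram matrix. So the integers $\langle v_i,v_j\rangle-\langle a_i,a_j\rangle$, $i\in J$, are the coordinates of a non-zero vector of length at most $|v_j|+|a_j|\leq R$. The $j$-th factor of $P_s$ therefore vanishes.\\

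\textbf{Step 3.} \textit{Evaluating $P_s$ with handles of high level}\\

Put
\[
E=\binom{r+1}2+\Big\lceil72\,r\sqrt{n\,2^S}\,\Big\rceil\leq Cn^2(\log n)^2.
\]
Consider sewn surfaces with $r+E$ handles. We fix the points of the first $r$ handles once and for all. The remaining $E$ handles are called \textit{auxiliary}, and their points may vary. For a configuration $(L,v)$ define, in the notation of \eqref{eq:U},
\[
A(L,v)=\sum_{u\in L^E}\ \prod_{l>r}\rho_l^{|u_l|^2/2}\cdot U^{T(v,u)}\Big|_{\rho_1=\dots=\rho_r=0},
\]
where $u=(u_l)_{r<l\leq r+E}$. This is a power series in the auxiliary parameters. Let $A_\bm(L,v)$ be its coefficient of $\rho^\bm$. The constant term is $W(T(v))$, where $W(T)\neq0$ is the value of $U^T$ at $\rho=0$. It does not depend on the auxiliary points.

\begin{cla}
For $1\leq s\leq S$ there is a finite linear combination $f_s$ of the functions $A_\bm$, for various $\bm$ and various auxiliary points, such that
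\[
f_s(L,v)=W(T(v))\,P_s(T(v))
\]
for every configuration that is correct at the stages $0,\dots,s-1$.
\label{cla:measure}
\end{cla}

\textbf{proof of Claim~\ref{cla:measure}} Put $m=2^{s-1}$. We use only levels $m_l\leq m$, so we may compute modulo the ideal generated by the $\rho_l^{m+1}$. Write
\[
A(L,v)=U^{T(v)}\cdot\Theta(L,v),
\]
where $\Theta(L,v)=1+O(\rho)$ collects the factors that involve $u$.

Only vectors with $|u_l|^2\leq2m$ contribute to $\Theta$, and these lie in $L_{s-1}$. The term of $u$ depends only on the numbers $\langle u_l,u_{l'}\rangle$ and $\langle u_l,v_j\rangle$. By \textbf{Claim~\ref{cla:layer}} we thus have $\Theta(L,v)\equiv\Theta(\Lambda,a)$ for every configuration that is correct at the stages below $s$. On these configurations $A_\bm=W(T)\,p_\bm(T)$, where $T=T(v)$ and $p_\bm$ is the coefficient of $\rho^\bm$ in
\[
\exp\Big(\frac12\sum_{i,j\leq r}T_{ij}\log\frac{U_{ij}(\rho)}{U_{ij}(0)}\Big)\cdot\Theta(\Lambda,a).
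\]
This is a polynomial in $T$ of degree at most $|\bm|=\sum m_l$. By \eqref{eq:first}, its homogeneous part of degree $|\bm|$ is
\begin{equation}
\prod_{l>r}\frac{\sigma_l(T)^{m_l}}{m_l!},\qquad\sigma_l(T)=-\sum_{i,j\leq r}T_{ij}\,\omega_i(z_l)\,\omega_j(w_l).
\label{eq:top}
\end{equation}

As $z_l\to z_i$ and $w_l\to w_j$, the linear form $(z_l-z_i)(w_l-w_j)\sigma_l$ tends to $T_{ij}$. A monomial $\prod_{i\leq j}T_{ij}^{d_{ij}}$ of degree $d\leq D_s$ is a product of
\[
\sum_{i\leq j}\lceil d_{ij}/m\rceil\leq\binom{r+1}2+\frac{D_s}m\leq E
\]
powers of single entries, each with exponent at most $m$. It is therefore a limit of multiples of the products \eqref{eq:top} with $|\bm|=d$. Linear subspaces of a finite-dimensional space are closed, so these products span all homogeneous polynomials of degree $d$. By induction on $d$, the $p_\bm$ span a space that contains all polynomials of degree at most $D_s$. In particular it contains $P_s$. $\square$\\

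\textbf{Step 4.} \textit{Combining the stages}\\

Take $S$ sewn surfaces as in Step 3, and let $\tau$ be the block diagonal matrix of their period matrices. It lies in the closure of $\J_{g'}$, where
\[
g'=S(r+E)\leq Cn^2(\log n)^3.
\]
Write a tuple in $L^{g'}$ as $(v^{(s)},u^{(s)})_{1\leq s\leq S}$ with $v^{(s)}\in L^r$ and $u^{(s)}\in L^E$. We apply \textbf{Lemma~\ref{lem:diff}} to the following polynomial in its Gram matrix:
\[
P_0\big(T(v^{(1)})\big)\cdot\prod_{s=1}^S\prod_{j=1}^r\prod_{c=0}^{h_j-1}\big(|v_j^{(s)}|^2-2c\big)\cdot\prod_{s=2}^S\prod_{j=1}^r\prod_{c=-2h_j}^{2h_j-1}\big(\langle v_j^{(1)},v_j^{(s)}\rangle-c\big).
\]
Its degree is at most $D_0+5Sr2^S\leq Cn^2(\log n)^3$. So the lemma applies if $G\geq Cn^2(\log n)^3$ with a large enough $C$.

In the resulting identity take the coefficient in which, on each of the $S$ surfaces, the $j$-th handle has level $h_j$ for $j\leq r$. On the $s$-th surface let the auxiliary handles have arbitrary levels $\bm^{(s)}$. Only tuples with $|v_j^{(s)}|^2\leq2h_j$ contribute. The first product forces equality here, and the second then forces $v^{(s)}=v^{(1)}$ for all $s$. On the remaining tuples both products are non-zero constants. We obtain
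\[
\sum_{(L,v)}c_L\,P_0(T(v))\prod_{s=1}^SA_{\bm^{(s)}}(L,v)=0,
\]
where the sum runs over all configurations. The levels and the auxiliary points can be chosen independently on the $S$ surfaces. Taking linear combinations gives
\begin{equation}
\sum_{(L,v)}c_L\,P_0(T(v))\prod_{s=1}^Sf_s(L,v)=0.
\label{eq:final}
\end{equation}

Suppose that a configuration is not correct at all stages, and let $s$ be the first stage at which it fails. If $s=0$, then $P_0$ vanishes on it. If $s\geq1$, then $f_s$ vanishes on it by \textbf{Claim~\ref{cla:measure}}. By \textbf{Claim~\ref{cla:layer}} with $s=S$, the configurations that are correct at all stages are exactly the pairs $(\Lambda,\phi(a))$ with $\phi\in\Aut(\Lambda)$. So \eqref{eq:final} reads
\[
c_\Lambda\,|\Aut(\Lambda)|\,W(T(a))^S=0,
\]
and $c_\Lambda=0$. This proves \textbf{Theorem~\ref{thm:indep}}. $\square$\\

\textbf{proof of Theorem~\ref{thm:dim}} We may assume that $k\geq1$. Put $d=\lceil g/2\rceil+1$ and $b=2g+2d-2\leq3g+1$. Let $X\subset\C^b$ be the set of tuples with distinct entries. Let $\mathcal H\to X$ be the Hurwitz space of connected covers of the sphere of degree $d$ with simple branching over these $b$ points and no other branching. It is an unramified covering of $X$ of degree $R\leq\binom d2^b\leq g^{2b}$. It carries a family of curves of genus $g$, and its image in the moduli space of curves is dense (\cite{acg}, chap.~XXI). A form $F$ of weight $k$ defines a section of $\lambda^k$ over $\mathcal H$, where $\lambda$ is the determinant of the Hodge bundle.

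We use the following bound. For a smooth family of curves of genus $g$ over a connected hyperbolic algebraic curve $B$, the section defined by $F$ is either zero or has at most $\frac12kg|\chi(B)|$ zeros, counted with multiplicity. Indeed, after a finite unramified covering of $B$ the family extends to a semistable family over the compactification. The section extends holomorphically by the Koecher principle \cite{fc}, and Arakelov's inequality states that $\deg\lambda\leq\frac g2|\chi(B)|$ (see \cite{de}).

Fix $x\in X$ and put $\mu=kgb^2$. Suppose that $F$ vanishes to order at least $\mu$ at all $R$ points of $\mathcal H$ above $x$. A general line through $x$ meets $X$ in a sphere with $\binom b2+1$ punctures. Let $B$ be a component of its preimage in $\mathcal H$, of degree $R'$ over the line. Then $|\chi(B)|\leq R'\binom b2$, while $F$ has at least $R'\mu$ zeros on $B$. So $F$ vanishes on $B$. These curves are dense in $\mathcal H$, and hence $F$ vanishes on $\J_g$.

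The restrictions to $\J_g$ therefore span a space of dimension at most
\[
R\binom{\mu+b}b\leq g^{2b}\big(e(1+kgb)\big)^b\leq g^{(15+o(1))g}.
\]
This proves \textbf{Theorem~\ref{thm:dim}}. $\square$\\

\textbf{proof of Theorem~\ref{thm:main}} Let $F$ be a Schottky relation of weight $k\leq c\sqrt g/(\log g)^{3/2}$. Forms of weight $0$ are constant, so $k>0$. Since $2k<g$, Freitag's theorem shows that $F$ is a combination of theta series of rank $n=2k$. For small $c$ we have $g\geq Cn^2(\log n)^3$, which contradicts \textbf{Theorem~\ref{thm:indep}}. This is the lower bound.

For the upper bound let $k$ be the largest multiple of $4$ with $k\leq6\sqrt g$. By the mass formula (\cite{cs}, chap.~16), with $B_j$ the Bernoulli numbers,
\[
|\LL_{2k}|\geq\frac{|B_k|}{2k}\prod_{j=1}^{k-1}\frac{|B_{2j}|}{4j}=\exp\big(k^2\log k+O(k^2)\big)=g^{(18+o(1))g}.
\]
For large $g$ we have $g\geq2k$. Then the $\theta_L$, $L\in\LL_{2k}$, are linearly independent on $\HH_g$, because the Gram matrix of a basis of $L$, padded with zeros, occurs in $\theta_L$ and in no other of these series. By \textbf{Theorem~\ref{thm:dim}} their restrictions to $\J_g$ span a space of dimension at most $g^{16g}$. So a non-zero combination of them vanishes on $\J_g$, and $w_g\leq6\sqrt g$. $\square$

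\end{document}
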